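\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\dH}{\dot H^1}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{abstract}
We study the focusing energy-critical Schr\"odinger equation on $\R^n$, $n\ge7$, near a sum of $J\ge2$ ground states with distinct velocities. The linearization at each of them has an eigenvalue at the threshold zero. We show that a solution which stays close in $\dH$ to a separating multi-soliton is global and has the form
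$$u(t)=\sum_{j=1}^J W_{\sigma_j(t)}+e^{it\Delta}u_++o_{\dH}(1),\qquad t\to\infty,$$
with convergent scales and velocities. Every small perturbation can be made to stay close by adjusting $J$ real parameters. Conversely, every choice of scales, distinct velocities and radiation $u_+\in\dH$, of any size, is the final state of a solution. We make no assumption of symmetry, spatial decay or finite mass, and no spectral hypothesis.
\end{abstract}

\title[Multi-solitons with threshold eigenvalues]{Asymptotic stability and final states of multi-solitons for the energy-critical Schr\"odinger equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the long time behavior of solutions of
\begin{equation}\label{NLS}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=\tfrac{n+2}{n-2},
\end{equation}
with data in the energy space $\dH(\R^n)$. Throughout, $n\ge7$, $\nu=\frac{n-2}2$, $q=\frac{2n}{n-2}$ and $\la x\ra=(1+|x|^2)^{1/2}$. The ground state
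$$W(x)=(n(n-2))^{\nu/2}\la x\ra^{2-n}$$
is a stationary solution. For $\sigma=(\theta,\lambda,y,v)\in\R\times(0,\infty)\times\R^n\times\R^n$ we write
$$g_\lambda=\lambda^{-\nu}g(\cdot/\lambda),\qquad \Gamma_\sigma g(x)=e^{i\theta+iv\cdot(x-y)}g(x-y),\qquad g_\sigma=\Gamma_\sigma g_\lambda .$$
The solitons of \eqref{NLS} that we consider are the solutions $W_{\sigma(t)}$ with $\sigma(t)=(\theta+|v|^2t,\lambda,y+2vt,v)$. The soliton resolution conjecture predicts that bounded solutions split into solitons and a free wave. It raises two basic questions. Does a solution near a sum of solitons split in this way, and which splittings occur?

For energy-subcritical powers these questions have a long history. Multi-solitons were constructed by Merle, Martel--Merle and C\^ote--Martel--Merle \cite{Mer,MM,CMM}, and their orbital stability was studied in \cite{MMT}. Rodnianski--Schlag--Soffer \cite{RSS} and Perelman \cite{Per} proved asymptotic stability for localized perturbations of weakly interacting solitons, under spectral hypotheses. See \cite{CM} for recent work in one dimension, and \cite{CJ} for the Klein--Gordon equation in the energy space. In all of these works the solitons decay exponentially, and a gap separates the zero modes of the linearized operator from its continuous spectrum.

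For \eqref{NLS} there is no gap. The dynamics below, at and slightly above the energy of one ground state are studied in \cite{KM,KV,DM,NR}. When $n=3$ the scale of a single soliton need not converge \cite{OP,Sch,Kim2}. For the heat equation with $n\ge7$, concentration near one ground state is excluded in \cite{CMR}. Jendrej \cite[Section 1.2]{Jend} mentions a related result of Perelman for one soliton of \eqref{NLS}, which we have not seen. With more than one soliton, the known solutions are the radial two-bubbles of Jendrej \cite{Jend} and Jendrej--Li--Xu \cite{JLX}. Travelling multi-solitons exist for the critical wave equation in five dimensions \cite{MM2}. For \eqref{NLS} we know of no earlier construction of travelling multi-solitons, and of no result on their stability.

To state our results, we say that a solution on $[T,\infty)$ has \emph{final state} $((\lambda_j,v_j)_{j=1}^J,u_+)$ if there are continuous functions $\theta_j,y_j$ with $\theta_j(t)/t\to|v_j|^2$ and $y_j(t)/t\to2v_j$ such that
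\begin{equation}\label{final}
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^JW_{(\theta_j(t),\lambda_j,y_j(t),v_j)}-e^{it\Delta}u_+\Big\|_{\dH}=0 .
\end{equation}
Fix $J\ge2$, scales $\lambda^0_j>0$ and pairwise distinct velocities $v_j^0\in\R^n$. Let $\cM$ be the set of sums $\sum_jW_{\sigma_j}$ with these scales and velocities and with arbitrary phases and positions. We start from parameters $\sigma_j^0=(\theta_j^0,\lambda_j^0,y_j^0,v_j^0)$ whose free trajectories separate,
\begin{equation}\label{sep}
|y_j^0-y_k^0+2t(v_j^0-v_k^0)|\ge D+ct\qquad (t\ge0,\ j\ne k).
\end{equation}
Here $c>0$ is fixed and $D$ is large. The linearized flow at $W$ has an exponentially growing mode $\cY$, recalled in Section~\ref{sec:res}, so stability can only be conditional. We write $[0,T_+)$ for the forward lifespan of a solution.

\begin{theorem}\label{thm:stab}
Let $n\ge7$. There are $\delta_0,\delta_1,C>0$, depending only on $n$, $c$ and $(\lambda_j^0,v_j^0)_j$, such that the following hold whenever \eqref{sep} does.
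\begin{enumerate}
\item Let $u$ solve \eqref{NLS}. Suppose that $\delta:=\|u(0)-\sum_jW_{\sigma_j^0}\|_{\dH}+D^{-1}\le\delta_0$ and that $\dist_{\dH}(u(t),\cM)\le\delta_0$ for all $t\in[0,T_+)$. Then $T_+=\infty$, and $u$ has a final state $((\lambda_j,v_j)_j,u_+)$ with
$$\sup_{t\ge0}\dist_{\dH}(u(t),\cM)+\|u_+\|_{\dH}+\sum_j\big(|\lambda_j-\lambda_j^0|+|v_j-v_j^0|\big)\le C\delta .$$
\item Let $w\in\dH$ and $\delta:=\|w\|_{\dH}+D^{-1}\le\delta_1$. There is $h\in\R^J$ with $|h|\le C\delta$ such that the solution with
$$u(0)=\sum_j\big(W_{\sigma_j^0}+h_j\cY_{\sigma_j^0}\big)+w$$
satisfies the hypotheses of part (1).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:final}
Let $n\ge7$. For every $u_+\in\dH$ there is a solution of \eqref{NLS} on some interval $[T_0,\infty)$ with final state $((\lambda_j^0,v_j^0)_j,u_+)$. If $u_+=0$, one can take $\theta_j(t)=\theta_j^0+|v_j^0|^2t$ and $y_j(t)=y_j^0+2v_j^0t$ for any prescribed $\theta_j^0,y_j^0$, and the norm in \eqref{final} is then $O(t^{-1})$.
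\end{theorem}

The relative velocities need not be large, and $u_+$ need not be small in Theorem~\ref{thm:final}. We do not prove that $h$ is unique, and we do not treat collisions or dimensions $n\le6$.

Our analysis has a linear analogue in the work of Goldberg and Green \cite{GGodd,GGeven}. For $-\Delta+V$ with an eigenvalue at zero and $n\ge5$, they show that the loss of dispersion is carried by terms of finite rank. The worst of these has rank one and size $|t|^{2-n/2}$. It sees an eigenfunction $\psi$ only through $\int V\psi$, which is a constant times the coefficient of $|x|^{2-n}$ in $\psi$. When this moment vanishes, a leading term can be subtracted and decay is gained.

Their theorems do not apply here, because our potentials are matrices, move, and decay only like $|x|^{-4}$. The structure nevertheless persists. The translation modes $\partial_lW$ have vanishing moment, and we use them to show that the accelerations are integrable in time. The phase and scaling modes have nonzero moments. Their tails are proportional, so their slow part is a single complex functional, roughly $\int\xi\,|x|^{2-n}dx$ where $\xi$ is the remainder. Subtracting it from the equation for the scale leaves integrable terms. The restriction on $n$ is the condition that $|t|^{2-n/2}$ be integrable at infinity.

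Several ideas are borrowed. The treatment of zero energy by a finite dimensional reduction follows \cite{JN,GGeven}. Localized orthogonality conditions with a correction to the modulation equations were used by Gustafson--Nakanishi--Tsai \cite{GNT} for equivariant Schr\"odinger maps. Beceanu \cite{Bec} treated a slowly varying frame as a perturbation. The topological and compactness arguments follow \cite{Mer,CMM}. One further difficulty is that $\dH$ is not Galilean invariant, so that for $n=7,8$ the slow functional is not differentiable in the velocity. We get around this by averaging the velocity over a time $|x|^2$ at distance $|x|$ from the soliton.

Section~\ref{sec:res} proves a local decay estimate for the linearization at one soliton. Section~\ref{sec:int} sets up the modulation and bounds the interactions between solitons. In Section~\ref{sec:disp} we control the threshold modes, derive the main dispersive estimate and prove both theorems. Section~\ref{sec:spec} contains a spectral lemma and an integral estimate that are used along the way.

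\section{Resolvent estimates}\label{sec:res}

Let $\la g,h\ra=\operatorname{Re}\int g\bar h$, $\Lambda=\nu+x\cdot\nabla$ and $U=W^{p-1}=n(n-2)\la x\ra^{-4}$. For $\xi=a+ib$ put
$$\cV\xi=f'(W)\xi=pUa+iUb,\qquad L_+=-\Delta-pU,\qquad L_-=-\Delta-U,$$
and $\cQ(\xi)=\la L_+a,a\ra+\la L_-b,b\ra$. The linearized equation is $i\xi_t+\Delta\xi+\cV\xi=0$, that is, $a_t=L_-b$ and $b_t=-L_+a$.

We use the following known facts. On $\dH$, the operator $L_-$ is nonnegative with kernel spanned by $W$. The operator $L_+$ has one negative direction, and its kernel is spanned by $\Lambda W,\partial_1W,\dots,\partial_nW$ \cite{BE}. There are $\kappa>0$ and real radial Schwartz functions $\cY_1,\cY_2$ with
$$L_+\cY_1=-\kappa\cY_2,\qquad L_-\cY_2=\kappa\cY_1,\qquad 2\la\cY_1,\cY_2\ra=1,$$
see \cite{DM} and \cite[Section 2.1]{Jend}. Set $\cY=\cY_1+i\cY_2$ and $\alpha^\pm(\xi)=\la a,\cY_2\ra\pm\la b,\cY_1\ra$. Then $\alpha^+(\cY)=\alpha^-(\overline\cY)=1$, and $\dot\alpha^\pm=\pm\kappa\alpha^\pm$ along the linearized flow. Both functionals vanish on the tangent vectors $iW,\Lambda W,\partial_lW,ix_lW$ of the soliton family.

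Our test functions are
$$\cZ=\{iUW,\ U\Lambda W,\ U\partial_lW,\ i\partial_lW\ :\ 1\le l\le n\}.$$
Their matrix of pairings with the tangent vectors is diagonal and invertible. The usual compactness argument, as in \cite[Section 2.2]{Jend}, gives
\begin{equation}\label{coer}
\|\xi\|_{\dH}^2\les|\cQ(\xi)|+\alpha^+(\xi)^2+\alpha^-(\xi)^2+\sum_{\chi\in\cZ}\la\xi,\chi\ra^2 .
\end{equation}
Indeed, $\la L_+\cY_1,\cY_1\ra<0$ and $L_+\cY_1=-\kappa\cY_2$. Hence $L_+\ge0$ on $\cY_2^\perp$, with equality only on $\ker L_+$.

Write $L^2_s=\la x\ra^{-s}L^2$, and let $L^{q,2}$ be the Lorentz space. We use the norms
\begin{gather*}
\|g\|_X=\|g\|_{L^2_{-2}}+\|\nabla g\|_{L^2_{-2}},\qquad \|g\|_Y=\|g\|_{L^2_{5/4}}+\|\nabla g\|_{L^2_{5/4}},\\
\|g\|_{S(I)}=\|\nabla g\|_{L^2(I;L^{q,2})}.
\end{gather*}
Then $\cV$ maps $X$ to $Y$. Since $n\ge7$,
$$W,\ \Lambda W,\ \nabla W\in Y\subset L^{q'},\qquad xW\in H^1,\qquad \cZ\subset L^2_2 .$$
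Let $\cG F(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds$, where functions given on an interval are extended by zero. The endpoint Strichartz estimates \cite[Theorem 10.1]{KT} state that
\begin{equation}\label{Str}
\begin{gathered}
\|e^{it\Delta}g\|_{S}\les\|g\|_{\dH},\\
\|\cG(F+\tilde F)\|_{S\cap L^\infty\dH}\les\|\nabla F\|_{L^2L^{q'}}+\|\nabla\tilde F\|_{L^1L^2}.
\end{gathered}
\end{equation}
Uniformly in $\theta$, $y$ and bounded $v$, we also have
\begin{equation}\label{emb}
\begin{gathered}
\|\Gamma_\sigma^{-1}g\|_X\les\|\nabla g\|_{L^{q,2}},\qquad \|\nabla\Gamma_\sigma g\|_{q'}\les\|g\|_Y,\\
\|\Gamma_\sigma e^{it\Delta}\|_{Y\to X}\les\la t\ra^{-9/8}.
\end{gathered}
\end{equation}
The first two bounds follow from the H\"older and Sobolev inequalities in Lorentz spaces. The third follows from unitarity and the $L^{r'}\to L^r$ dispersive estimate with $\frac1r=\frac12-\frac9{8n}$.

Let $R_0^\pm(\tau)=(-\Delta-\tau\mp i0)^{-1}$ for $\tau\in\R$. As maps from $L^2_{5/4}$ to $L^2_{-2}$, and hence from $Y$ to $X$, these operators are compact, are norm continuous in $\tau$, and tend to zero as $|\tau|\to\infty$ \cite{Agm,Jen}.

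Modulation will produce source terms of the form
$$Z(m)=m_0W+im_1\Lambda W+im'\cdot\nabla W,\qquad m=(m_0,m_1,m')\in\R^{n+2}.$$
We treat $m$ as an additional unknown. For complex valued $a,b\in X$ and $\mu\in\mathbb C^{n+2}$, put
$$F_\pm=pUa\pm iUb,\qquad Z_\pm=\mu_0W\pm i(\mu_1\Lambda W+\mu'\cdot\nabla W).$$
Let $M(\tau)(a,b,\mu)$ consist of the two functions
$$a\pm ib-R_0^\pm(\pm\tau)(F_\pm-Z_\pm)$$
and the numbers $\int aU\Lambda W$, $\int aU\partial_lW$, $\int bUW$ and $\int b\,\partial_lW$.

\begin{lemma}\label{lem:inj}
$M(\tau)$ is injective for every $\tau\in\R$, including $\tau=0$.
\end{lemma}

\begin{proof}
A null vector satisfies
\begin{equation}\label{null}
L_+a-i\tau b=-\mu_0W,\qquad L_-b+i\tau a=-\mu_1\Lambda W-\mu'\cdot\nabla W .
\end{equation}
Suppose first that $\tau=0$. Then $a,b\in(-\Delta)^{-1}L^{q'}\subset\dH$. Pair the two equations with $\Lambda W$ and $W$, respectively. Since $\la W,\Lambda W\ra=-\|W\|_2^2\ne0$, we get $\mu_0=\mu_1=0$. As $L_-(x_lW)=-2\partial_lW$, it follows that $a\in\ker L_+$ and $b-\frac12\mu'\cdot xW\in\ker L_-$. The orthogonality conditions now give $a=b=0$ and $\mu'=0$.

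Suppose next that $\tau\neq0$, and put
$$\tilde a=a+(i\tau)^{-1}(\mu_1\Lambda W+\mu'\cdot\nabla W),\qquad \tilde b=b-(i\tau)^{-1}\mu_0W .$$
These solve \eqref{null} with zero right side. Each added function $\zeta$ satisfies $\zeta,\Delta\zeta\in Y$, so $\zeta=R_0^\pm(\pm\tau)(-\Delta\mp\tau)\zeta$. Therefore $\tilde a\pm i\tilde b=R_0^\pm(\pm\tau)\tilde F_\pm$, where $\tilde F_\pm=pU\tilde a\pm iU\tilde b\in L^2_2$. The sum
$$\sum_\pm\int \big(R_0^\pm(\pm\tau)\tilde F_\pm\big)\overline{\tilde F_\pm}=2\int\big( pU|\tilde a|^2+U|\tilde b|^2\big)$$
is real. The term at negative energy is real, and hence so is the term at positive energy. The Fourier transform of the corresponding $\tilde F_\pm$ therefore vanishes on the sphere $|\cdot|^2=|\tau|$. By Agmon's division theorem \cite[Theorem 3.2]{Agm}, the resolvent maps such a function of $L^2_2$ into $L^2_1$. Thus $\tilde a,\tilde b\in L^2$, and Lemma~\ref{lem:embedded} below, with $g=-i\tilde b$, shows that they vanish. The orthogonality conditions then give $\mu=0$.
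\end{proof}

\begin{corollary}\label{cor:line}
For every $\eta>0$ there is $C_\eta$ such that, for $\xi\in L^2(\R;X)$ and $m\in L^2(\R)$,
$$\|\xi\|_{L^2X}\le C_\eta\Big(\|\xi-\cG(Z(m)-\cV\xi)\|_{L^2X}+\sum_{\chi\in\cZ}\|\la\xi,\chi\ra\|_{L^2}\Big)+\eta\|m\|_{L^2}.$$
\end{corollary}

\begin{proof}
Apply the transform $\int e^{it\tau}\cdot\,dt$ to $\operatorname{Re}\xi$, $\operatorname{Im}\xi$ and $m$, and call the results $a,b,\mu$. The transforms of $\xi-\cG(Z(m)-\cV\xi)$, of its conjugate, and of the pairings $\la\xi,\chi\ra$ are the components of $M(\tau)(a,b,\mu)$.

For $|\tau|$ large, depending on $\eta$, the resolvents are small. Hence
$$\|(a,b)\|\les\|M(\tau)(a,b,\mu)\|+\eta|\mu| .$$
For the remaining $\tau$, the operators $M(\tau)$ form a continuous family of compact perturbations of a map with closed range and finite dimensional kernel. They are injective by Lemma~\ref{lem:inj}, so they are uniformly bounded below. Plancherel's theorem finishes the proof.
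\end{proof}

We need a version on finite intervals. It requires control of the growing mode.

\begin{prop}\label{prop:lin}
Let $I=[0,T]$, $\xi\in L^2(I;X)$, $m\in L^2(I)$, and $s=\cG(Z(m)-\cV\xi)$. With all norms taken on $I$, and with $C_\eta$ independent of $T$,
$$\|\xi\|_{L^2X}\le C_\eta\Big(\|\xi-s\|_{L^2X}+\sum_{\chi\in\cZ}\|\la\xi,\chi\ra\|_{L^2}+\|\alpha^+(\xi)\|_{L^2}\Big)+\eta\|m\|_{L^2}.$$
\end{prop}

\begin{proof}
Let $g=\xi-s$, let $B$ be the sum in parentheses, and let $B_1=B+\|\xi\|_{L^2X}+\|m\|_{L^2}$. We have $s\in C(I;H^1)$, $s(0)=0$, and
$$is_t+\Delta s+\cV s=Z(m)-\cV g .$$
The linearized flow conserves $\cQ$, and $iZ(m)$ lies in the kernels of $\cQ$ and $\alpha^-$. Hence
$$\Big|\frac d{dt}\cQ(s)\Big|\les\|s\|_X\|g\|_X,\qquad \Big|\frac d{dt}\alpha^-(s)+\kappa\alpha^-(s)\Big|\les\|g\|_X .$$
This gives $|\cQ(s(T))|\les BB_1$ and $\|\alpha^-(s)\|_{L^2}\les B$. So each linear functional $\ell$ in \eqref{coer} satisfies $\|\ell(s)\|_{L^2}\les B$. The equation gives $\|\partial_t\ell(s)\|_{L^2}\les B_1$, and therefore $\ell(s(T))^2\les BB_1$. By \eqref{coer}, $\|s(T)\|_{\dH}^2\les BB_1$.

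For $t>T$ we have $\cG(Z(m)-\cV\xi)=e^{i(t-T)\Delta}s(T)$. Corollary~\ref{cor:line}, \eqref{Str} and \eqref{emb} now give
$$\|\xi\|_{L^2X}\le C_\eta\big(B+(BB_1)^{1/2}\big)+\eta\|m\|_{L^2}.$$
The claim follows from Young's inequality, after renaming $\eta$.
\end{proof}

By scaling, the proposition also holds at each scale $\lambda_j^0$. At scale $\lambda$ one uses $\cV_\lambda=f'(W_\lambda)$, the test functions $\chi(\cdot/\lambda)$, and
\begin{gather*}
Z_\lambda(m)=m_0W_\lambda+im_1(\Lambda W)_\lambda+im'\cdot\nabla(W_\lambda),\\
\alpha^\pm_\lambda(\xi)=\lambda^{-2}\big(\la a,(\cY_2)_\lambda\ra\pm\la b,(\cY_1)_\lambda\ra\big).
\end{gather*}

\section{The interaction terms}\label{sec:int}

A solution of \eqref{NLS} means a function in $C(I;\dH)$ whose $S$ norm is finite on compact subintervals. Solutions exist locally, are unique, and depend continuously on their data. They continue past any finite time up to which their $S\cap L^\infty\dH$ norm is bounded \cite{CW,TV}.

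Given $u$ and $\sigma=(\sigma_1,\dots,\sigma_J)$, we write $\Gamma_j=\Gamma_{\sigma_j}$, $W_j=W_{\sigma_j}$, and
\begin{gather*}
\eps=u-\sum_jW_j,\qquad \xi_j=\Gamma_j^{-1}\eps,\qquad \alpha_j^\pm=\alpha^\pm_{\lambda_j}(\xi_j),\\
d=\min_{j\ne k}|y_j-y_k|,\qquad \rho=d^{-\nu}+\sum_j\|\xi_j\|_{L^2_{-2}} .
\end{gather*}
We work under the conditions
\begin{gather}
\|\eps\|_q+d^{-1}+\sum_j\big(|\lambda_j-\lambda_j^0|+|v_j-v_j^0|\big)\le\gamma,\label{small}\\
\la\xi_j,\chi(\cdot/\lambda_j)\ra=0\qquad(\chi\in\cZ,\ 1\le j\le J).\label{orth}
\end{gather}
The small constant $\gamma$ is fixed in Section~\ref{sec:disp}. Until then, $o(1)$ denotes a quantity that tends to zero with $\gamma$, uniformly in everything else. Note that $\rho\les\|\eps\|_q+d^{-\nu}\les\gamma$.

\begin{lemma}\label{lem:mod}
Suppose $(u,\sigma')$ satisfies \eqref{small}. In a ball about $\sigma'$ whose radius is independent of $\gamma$, there is exactly one $\sigma$ satisfying \eqref{orth}, and
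$$|\sigma-\sigma'|\les\Big\|u-\sum_jW_{\sigma_j'}\Big\|_q .$$
It depends continuously on $u\in L^q$, and is $C^1$ in $t$ when $u$ is a solution.
\end{lemma}

\begin{proof}
Differentiate the pairings $\la\eps,\Gamma_j\chi(\cdot/\lambda_j)\ra$ in $\sigma$. A derivative of the test function is $O(\la x-y_j\ra^{2-n})$, which is bounded in $L^{q'}$, so it contributes $O(\|\eps\|_q)$. A derivative of $W_k$ with $k\ne j$ contributes $O(d^{5-n})$. The derivatives of $W_j$ give the invertible matrix of pairings between $\cZ$ and the tangent vectors. So on a fixed small ball the Jacobian is close to a fixed invertible matrix, and the contraction principle applies. Regularity in $t$ follows from $u_t\in C(I;\dot H^{-1})$.
\end{proof}

We call a $C^1$ path $\sigma(t)$ satisfying \eqref{small} and \eqref{orth} a \emph{modulation} of the solution $u$. By the lemma, a modulation can be continued as long as the inequality in \eqref{small} is strict. Define $m^j\in\R^{n+2}$ by
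$$m^j_0=\dot\theta_j+|v_j|^2-\dot y_j\cdot v_j,\qquad m^j_1=\dot\lambda_j/\lambda_j,\qquad (m^j)'=\dot y_j-2v_j,$$
and let $|m|=\sum_j|m^j|$ and $|\dot v|=\sum_j|\dot v_j|$. Substitution in \eqref{NLS} gives
\begin{equation}\label{eq:eps}
i\eps_t+\Delta\eps=\sum_j\Gamma_j\big(F_j+\dot v_j\cdot xW_{\lambda_j}\big)-N,
\end{equation}
where
$$F_j=Z_{\lambda_j}(m^j)-\cV_{\lambda_j}\xi_j,\qquad N=f(u)-\sum_j\big(f(W_j)+f'(W_j)\eps\big).$$
In the frame of the $j$th soliton, with the index $j$ dropped, the same equation reads
\begin{equation}\label{eq:xi}
i\xi_t+\Delta\xi+\cV_\lambda\xi=Z_\lambda(m)+\dot v\cdot xW_\lambda+(m_0+im'\cdot\nabla+\dot v\cdot x)\xi-E,
\end{equation}
where
$$\Gamma_jE_j=f(u)-\sum_kf(W_k)-f'(W_j)\eps-\sum_{k\ne j}\Gamma_k\big(Z_{\lambda_k}(m^k)+\dot v_k\cdot xW_{\lambda_k}\big).$$

\begin{lemma}\label{lem:N}
Under \eqref{small},
\begin{align}
\|\nabla N\|_{q'}&\les o(1)\|\nabla\eps\|_{L^{q,2}}+d^{-\nu},\label{Nbd}\\
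\int|E_j|\la x\ra^{2-n}dx&\les\rho^2+\rho|m|+\gamma|\dot v| .\label{Ebd}
\end{align}
\end{lemma}

\begin{proof}
Let $w_k=\la x-y_k\ra^{2-n}$, so that $|\nabla W_k|\les|W_k|\approx w_k$. It suffices to work in the region where $y_k$ is the nearest center. There $w_l\les\omega:=(d+|x-y_k|)^{2-n}\les w_k$ for $l\ne k$, and $\|\omega\|_q\les d^{-\nu}$. Put $g=u-W_k$ and $N_k=f(W_k+g)-f(W_k)-f'(W_k)g$.

Since $1<p<2$, the map $f'$ is H\"older continuous of order $p-1$. Separating the cases $|g|\le|W_k|/2$ and $|g|>|W_k|/2$, we obtain
$$|N_k|\les w_k^{p-2}|g|^2,\qquad |\nabla N_k|\les|g|^{p-1}|\nabla g|+\min\big(w_k^{p-1}|g|,|g|^p\big).$$
Now $N=N_k+\sum_{l\ne k}\big(f'(W_k)W_l-f(W_l)-f'(W_l)\eps\big)$. Hence
$$|\nabla N|\les(|\eps|+\omega)^{p-1}(|\nabla\eps|+\omega)+\omega^{p-1}|\eps|+w_k^{p-1}\omega+w_k^{\frac78(p-1)}|\eps|^{1+\frac{p-1}8}.$$
Recall that $w_k^{p-1}=\la x-y_k\ra^{-4}$. By H\"older's inequality, the four terms are bounded in $L^{q'}$ by constant multiples of
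$$\gamma^{p-1}(\|\nabla\eps\|_q+d^{-\nu}),\qquad d^{-1}\|\xi_k\|_{L^2_{-2}},\qquad d^{-\nu},\qquad \gamma^{\frac{p-1}8}\|\xi_k\|_{L^2_{-2}} .$$
For the last one we used $\la x\ra^{-3/2}\in L^{4n/3}$. With \eqref{emb}, this proves \eqref{Nbd}.

In the same region,
$$\Big|f(u)-\sum_lf(W_l)-f'(W_j)\eps\Big|\,w_j\les w_k^{p-1}|\eps|^2+w_k^p\,\omega .$$
When $j\neq k$, this uses $w_j\les\omega$ and $2|\eps|\omega\le|\eps|^2+\omega^2$. The right side has integral $O(\rho^2)$. The remaining terms of $E_j$ are handled by $\int w_jw_l\les d^{4-n}\le\rho$ and $\int w_j\la x-y_l\ra^{3-n}\les d^{5-n}\le\gamma$ for $l\ne j$.
\end{proof}

Differentiate \eqref{orth} in time and use \eqref{eq:xi} and \eqref{Ebd}. The terms $Z_\lambda(m)+\dot v\cdot xW_\lambda$ produce an invertible matrix acting on $(m^j,\dot v_j)$. All other terms are $O(\rho)+O(\gamma)(|m|+|\dot v|)$. Thus
\begin{equation}\label{mbd}
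|m|+|\dot v|\les\rho,\qquad |\dot y_j-2v_j^0|+\big|\dot\theta_j-|v_j^0|^2\big|\les\rho+|v_j-v_j^0|.
\end{equation}

The next lemma says that each soliton sees nearly the free Duhamel operator in its own frame, and receives little from the others.

\begin{lemma}\label{lem:frame}
For a modulation on any interval $I$,
$$\big\|\Gamma_j^{-1}\cG\,\Gamma_k-\delta_{jk}\cG\big\|_{L^2(I;Y)\to L^2(I;X)}=o(1).$$
\end{lemma}

\begin{proof}
By Galilean invariance, $\Gamma_j(t)^{-1}e^{i(t-s)\Delta}\Gamma_k(s)=\tilde\Gamma e^{i(t-s)\Delta}$, where $\tilde\Gamma$ has the parameters
\begin{gather*}
\tilde v=v_k(s)-v_j(t),\qquad \tilde y=y_k(s)+2(t-s)v_k(s)-y_j(t),\\
\tilde\theta=\theta_k(s)+(t-s)|v_k(s)|^2-\theta_j(t)-v_j(t)\cdot\tilde y .
\end{gather*}
By \eqref{emb}, the region $t-s>T_1$ contributes $O(T_1^{-1/8})$ to the norm. Fix $T_1$ large. By Cauchy--Schwarz in $s$, the rest has norm at most
$$T_1^{1/2}\sup_s\ \sup_{\|g\|_Y\le1}\big\|(\tilde\Gamma-\delta_{jk})e^{i(t-s)\Delta}g\big\|_{L^2_t([s,s+T_1]\cap I;X)} .$$

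Split $g$ at a frequency $K$. For $t\in[s,s+T_1]$ the center $\tilde y$ moves by $O(T_1)$, so the weight in $X$ may be frozen at a cost depending on $T_1$. The local smoothing estimate \cite{CS}, $\|\la x\ra^{-2}e^{it\Delta}g\|_{L^2_{t,x}}\les\|g\|_{\dot H^{-1/2}}$, then bounds the high frequencies by $C(T_1)K^{-1/2}$. Fix $K$ large.

The low frequency functions $e^{i\tau\Delta}P_{\le K}g$, with $0\le\tau\le T_1$ and $\|g\|_Y\le1$, form a precompact subset of $H^1$. If $j=k$, then $\tilde\theta,\tilde y,\tilde v=O(\gamma T_1)$ by \eqref{mbd}. If $j\ne k$, then $|\tilde y|\ge\gamma^{-1}-O(T_1)$. In both cases the maps $\tilde\Gamma-\delta_{jk}:H^1\to X$ are bounded and tend strongly to zero with $\gamma$. The convergence is uniform on precompact sets.
\end{proof}

\section{Dispersive estimates: the threshold modes}\label{sec:disp}

We will show that $\rho\in L^2_t$. By \eqref{mbd} this puts $\dot v_j$ and $\dot\lambda_j$ in $L^2_t$, which does not keep $v_j$ and $\lambda_j$ near their initial values. We first improve these bounds, treating the zero modes according to whether their moment $\int V\psi$ vanishes.

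\subsection{Modes with vanishing moment}

\begin{lemma}\label{lem:v}
For a modulation, $|\dot v|\les\rho^2$ and $\dot\alpha_j^\pm=\pm\kappa\lambda_j^{-2}\alpha_j^\pm+O(\rho^2)$.
\end{lemma}

\begin{proof}
Differentiate $\la b,\partial_lW_\lambda\ra=0$ using \eqref{eq:xi}. The linear term vanishes because $L_+\partial_lW=0$, and the contribution of $Z_\lambda(m)$ vanishes by parity. As $\nabla W\in L^2_2$, the terms containing both $m$ and $\xi$ are $O(\rho|m|)$. As $|x||\nabla W|\in L^{q'}$, the term containing $\dot v\cdot x\xi$ is $O(\gamma|\dot v|)$. Since $\la x_lW,\partial_lW\ra\ne0$, we conclude from \eqref{Ebd} and \eqref{mbd} that $|\dot v_j|\les\rho^2+\gamma|\dot v|$. Now sum over $j$.

The equation for $\alpha_j^\pm$ follows from \eqref{eq:xi} in the same way, because $\alpha^\pm$ vanish on the tangent vectors.
\end{proof}

\subsection{Modes with nonzero moment}

The functions $W$ and $\Lambda W$ do not belong to $L^2_2$ when $n=7,8$. Also, the pairing of $W$ with the term $\dot v\cdot x\xi$ in \eqref{eq:xi} may diverge. The following lemma, proved in Section~\ref{sec:spec}, supplies a modified test function.

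\begin{lemma}\label{lem:Psi}
Let $v\in C^1([t_1,t_2];\R^n)$. There is a function $\Psi(t,x)$, $C^1$ in $t$ and smooth in $x$, with $|\Psi|+\la x\ra|\nabla\Psi|\les1$, such that
$$e_\Psi:=\la x\ra^{1-n}|\Psi-1|+\la x\ra^{4-n}\big(|(\partial_t-i\dot v\cdot x)\Psi|+|\Delta\Psi|+\la x\ra^{-1}|\nabla\Psi|\big)$$
satisfies $\|e_\Psi\|_{L^2_{t,x}}^2\les\|\dot v\|_{L^1}$. If $v$ is constant then $\Psi=1$, and otherwise $\Psi$ has compact support.
\end{lemma}

\begin{lemma}\label{lem:scale}
For a modulation on $[t_1,t_2]$,
$$|\lambda_j(t_2)-\lambda_j(t_1)|\les\|\eps(t_1)\|_q+\|\eps(t_2)\|_q+\int_{t_1}^{t_2}\rho^2\,dt .$$
\end{lemma}

\begin{proof}
Drop the index $j$, and let $L_\pm$ denote the operators at scale $\lambda$. Normalize the two zero modes so that they have the same tail:
$$\phi=\lambda^{-\nu}W_\lambda,\qquad \psi=-\nu^{-1}\lambda^{-\nu}(\Lambda W)_\lambda=\frac{|x|^2-\lambda^2}{|x|^2+\lambda^2}\,\phi .$$
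Then $L_-\phi=L_+\psi=0$. The leading terms cancel in $\psi-\phi$, $\partial_\lambda\phi$ and $\partial_\lambda\psi$, all of which are $O(\la x\ra^{-n})$. With $\Psi$ from Lemma~\ref{lem:Psi}, define
$$A=A_1+iA_2=\int\xi\,\Psi\phi\,dx+i\int b\,(\psi-\phi)\,dx .$$
Splitting $\int|\xi|\la x\ra^{2-n}$ at $|x|=R\ge1$ gives $|A|\les\rho R^{1/2}+\gamma R^{-1/2}$. Choose $R\approx\gamma/\rho$. Together with H\"older's inequality, this gives
\begin{equation}\label{Abd}
|A|^2\les\gamma\rho,\qquad |A|\les\|\eps\|_q .
\end{equation}

We differentiate $A$ using \eqref{eq:xi}, and move all spatial derivatives onto the test functions. The terms are of four kinds.

(i) The terms from $\Delta\xi+\cV_\lambda\xi$ and from $Z_\lambda(m)$, with $\Psi$ replaced by $1$. The former add up to $\int bL_-\phi-i\int aL_+\psi=0$. With $K=\|W\|_2^2$, the latter add up to
$$m_1\int(\Lambda W)_\lambda\phi-im_0\int W_\lambda\psi=-K\lambda^{2-\nu}(m_1+im_0/\nu).$$

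(ii) The errors made in that replacement, together with $\int\xi\phi\,(\partial_t-i\dot v\cdot x)\Psi$. These are $O(\rho\|e_\Psi\|_{L^2_x})$. Here we use $|\Delta\phi|+U\phi\les\la x\ra^{-n-2}$ for the terms in $\xi$, and \eqref{mbd} with $\la x\ra^{3-n}\in L^2$ for the terms in $m$.

(iii) The term $-im_0\int\xi\Psi\phi$, which equals $-im_0A+O(\rho^2)$.

(iv) All remaining terms. These are $O(\rho^2)$ by \eqref{Ebd}, \eqref{mbd} and Lemma~\ref{lem:v}. Indeed, $\nabla(\Psi\phi)$ and $\partial_\lambda\phi$ are bounded in $L^2_2$, as are $\psi-\phi$ and its derivatives in $x$ and $\lambda$. Moreover $|x|W\phi\in L^1$ and $|x|(\psi-\phi)\in L^{q'}$.

Therefore
$$\dot A_1=-K\lambda^{1-\nu}\dot\lambda+m_0A_2+e_1,\qquad \dot A_2=-\frac K\nu\lambda^{2-\nu}m_0-m_0A_1+e_2,$$
where $\int(|e_1|+|e_2|)\,dt\les\int\rho^2dt$ by Lemmas~\ref{lem:v} and \ref{lem:Psi}. The second equation lets us eliminate $m_0A_2$ from the first:
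$$\frac d{dt}\Big[A_1+\frac{\nu}{2K}\lambda^{\nu-2}A_2^2-\frac K{\nu-2}\lambda^{2-\nu}\Big]=O\big(|e_1|+|e_2|+|m||A|^2\big).$$
By \eqref{mbd} and \eqref{Abd}, $|m||A|^2\les\rho^2$. Integrate in time and use the second bound in \eqref{Abd}.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
There are $\gamma,\delta_*>0$ with the following property. Let $\sigma$ be a modulation of a solution on $I=[t_0,t_1]$, and let $z(t)=e^{i(t-t_0)\Delta}\eps(t_0)$. Suppose that
$$\delta_I:=\|z\|_{S(I)}+\|z\|_{L^\infty(I;L^q)}+\|d^{-\nu}\|_{L^2(I)\cap L^\infty(I)}+\sup_I|\alpha^+|\le\delta_* .$$
Then, with a constant independent of $I$,
$$\|\eps\|_{S(I)}+\|\eps-z\|_{L^\infty\dH}+\|\rho\|_{L^2\cap L^\infty}+\|\dot v\|_{L^1}+\max_j\sup_{I}|\lambda_j-\lambda_j(t_0)|\les\delta_I .$$
The same holds with $t_0$ replaced by $t_1$ and $\alpha^+$ by $\alpha^-$.
\end{prop}

\begin{proof}
Write $\delta=\delta_I$, $\Sigma=\|\eps\|_{S(I)}$ and $\Xi=\sum_j\|\xi_j\|_{L^2X}$. By \eqref{emb} and \eqref{mbd},
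$$\Xi\les\Sigma,\qquad \|\rho\|_{L^2}+\|m\|_{L^2}+\sum_j\|F_j\|_{L^2Y}\les\Xi+\delta .$$
Lemmas~\ref{lem:N} and \ref{lem:v} give
\begin{equation}\label{errs}
\|\nabla N\|_{L^2L^{q'}}+\|\dot v\|_{L^1}\les \mathcal E:=\delta+o(1)\Sigma+\Sigma^2 .
\end{equation}
Applying \eqref{Str} to \eqref{eq:eps}, and using $xW\in H^1$, we get
\begin{equation}\label{Sigma}
\Sigma+\|\eps-z\|_{L^\infty\dH}\les\Xi+\mathcal E .
\end{equation}

It remains to bound $\Xi$. Duhamel's formula for \eqref{eq:eps} gives
$$\xi_j=\sum_k\Gamma_j^{-1}\cG\,\Gamma_kF_k+O_{L^2X}(\mathcal E)=\cG F_j+O_{L^2X}(\mathcal E),$$
where the second equality is Lemma~\ref{lem:frame}. Replace $\lambda_j(t)$ by $\lambda_j^0$ in $F_j$, in \eqref{orth} and in $\alpha_j^+$. This changes $F_j$ in $Y$, and changes the pairings, by at most $o(1)(|m|+\|\xi_j\|_X)$. Integrating the equation for $\alpha_j^+$ backward from $t_1$ gives
$$\|\alpha_j^+\|_{L^2}\les|\alpha_j^+(t_1)|+\|\rho^2\|_{L^2}\les\mathcal E .$$
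Proposition~\ref{prop:lin} at scale $\lambda_j^0$, summed over $j$, now yields $\Xi\le C_\eta\mathcal E+C\eta(\Xi+\delta)$. Fix $\eta$ small, so that $\Xi\les\mathcal E$. Then fix $\gamma$ so small that \eqref{Sigma} implies $\Sigma\les\delta+\Sigma^2$.

This inequality holds on every interval $[t_0,t]\subset I$, and the norm $\Sigma$ grows continuously from zero. So $\Sigma\les\delta$ if $\delta_*$ is small. The other bounds follow from \eqref{errs}, \eqref{Sigma} and Lemma~\ref{lem:scale}.

The last assertion follows from the symmetry $u(t)\mapsto\bar u(-t)$. It reverses the velocities, conjugates $\xi_j$, preserves \eqref{orth}, and exchanges $\alpha^+$ with $\alpha^-$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
(1) Take $\delta_0$ much smaller than $\gamma$ and $\delta_*$. Lemma~\ref{lem:mod} gives $\sigma(0)=\sigma^0+O(\delta)$, so that $\|\eps(0)\|_{\dH}\les\delta$. Continue the modulation as long as \eqref{small} holds and
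\begin{equation}\label{dboot}
d(t)\ge\tfrac12(D+ct).
\end{equation}

At such a time, choose $\sum_kW_{\sigma_k'}\in\cM$ within $2\delta_0$ of $u(t)$. It is within $O(\gamma)$ of $\sum_jW_j$ in $L^q$. So each $y_j$ lies at bounded distance from at least one center $y'_k$. As the $J$ points $y_j$ are far apart, there is exactly one such center. Compare the two sums on the unit ball about $y_j$. A soliton determines its parameters, up to multiples of $2\pi$ in the phase, by its restriction to a ball. By compactness, $\sigma_k'$ is therefore close to $\sigma_j$ when $\gamma$ is small, and $k=j$ because the velocities are distinct. Lemma~\ref{lem:mod} now gives $|\sigma-\sigma'|\les\delta_0$.

It follows that the left side of \eqref{small} is $O(\delta_0)$. By \eqref{mbd} and \eqref{sep}, $d(t)\ge D+ct-O(\delta_0)(1+t)$. Both conditions are thus improved, and the modulation exists on all of $[0,T_+)$.

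Put $a_*=\sup|\alpha^+|\les\delta_0$. Proposition~\ref{prop:main} applies on every $[0,t]$, with $\delta_I\les\delta+a_*$. Hence $\eps$ is bounded in $S\cap L^\infty\dH$ on $[0,T_+)$, and $T_+=\infty$. Since $\alpha^+$ is bounded, integrating its equation from $t=\infty$ gives $a_*\les\sup\rho^2\les(\delta+a_*)^2$. So $a_*\les\delta^2$, and all the quantities in the proposition are $O(\delta)$.

The gradient of the right side of \eqref{eq:eps} lies in $L^2L^{q'}+L^1L^2$ on $[0,\infty)$. Hence $e^{-it\Delta}\eps(t)$ converges in $\dH$ to some $u_+$. In particular, $\|\eps(t)\|_q\to0$ and $\rho(t)\to0$. Lemmas~\ref{lem:v} and \ref{lem:scale} show that $v_j(t)$ and $\lambda_j(t)$ converge, to limits $v_j$ and $\lambda_j$. Since $m\to0$, we get $\dot y_j\to2v_j$ and $\dot\theta_j\to|v_j|^2$. This proves \eqref{final} and the stated bounds.

(2) Let $\beta=B\delta$ with $B$ a large constant, and consider $|h|\le2\beta$. Lemma~\ref{lem:mod} gives $\sigma(0)=\sigma^0+O(\beta)$. Since $\alpha^+(\cY)=1$ and $\alpha^+$ vanishes on tangent vectors,
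\begin{equation}\label{init}
\alpha^+(0)=h+O(\|w\|_{\dH}+\beta^2+\beta D^{-1}).
\end{equation}
The error is at most $\beta/2$ if we choose $B$ large and then $\delta_1$ small.

As long as \eqref{small} and \eqref{dboot} hold and $|\alpha^+|\le\beta$, Proposition~\ref{prop:main} applies with $\delta_I\les\beta$. It gives $\dist(u(t),\cM)\les\beta$, improves \eqref{small} and \eqref{dboot}, and prevents blow-up. By Lemma~\ref{lem:v}, $\frac d{dt}|\alpha^+|>0$ when $|\alpha^+|$ reaches $\beta$.

Suppose that for every $h$ there is a first time $t_h\ge0$ with $|\alpha^+(t_h)|\ge\beta$. By transversality and continuous dependence, $h\mapsto\alpha^+(t_h)$ is continuous. This map has no zero in the ball $|h|\le2\beta$. On the boundary we have $t_h=0$, so there it is within $\beta/2$ of the identity by \eqref{init}. This contradicts Brouwer's theorem. Hence $|\alpha^+|<\beta$ for all time for some $h$, and this $h$ has the required property.
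\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}]
Let $z_+(t)=e^{it\Delta}u_+$, and for $t\ge1$ put
$$\beta_0(t)=\|z_+\|_{S([t,\infty))}+\sup_{s\ge t}\|z_+(s)\|_q+t^{-2}.$$
This function decreases to zero. Fix $c_0>0$ with $2c_0\le\kappa\lambda_j^{-2}$ throughout \eqref{small}. With $B$ a large constant, set
$$\beta(t)=Bc_0\int_0^\infty e^{-c_0s}\beta_0(\max(t-s,1))\,ds .$$
Then $\beta\ge B\beta_0$, $-c_0\beta\le\dot\beta\le0$, and $\beta(t)\to0$. Let $c_1=\frac14\min_{j\ne k}|v_j^0-v_k^0|$.

Fix $T_0$ large and $T>T_0$. For $h\in\R^J$ and $\zeta\in\R^{nJ}$ with $|h|\le2\beta(T)$ and $|\zeta|\le2$, solve \eqref{NLS} backward from
$$u(T)=\sum_j\big(W_{\sigma_j^T}+h_j(\overline\cY)_{\sigma_j^T}\big)+z_+(T),\qquad \sigma_j^T=\big(0,\lambda_j^0,(2v_j^0+c_1\zeta_j)T,v_j^0\big).$$
We follow the coordinates
$$H(t)=\frac{\alpha^-(t)}{\beta(t)},\qquad P(t)=\Big(\frac{y_j(t)-2v_j^0t}{c_1t}\Big)_{j=1}^J .$$
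As in \eqref{init}, $H(T)$ and $P(T)$ are within $\frac12$ of $h/\beta(T)$ and $\zeta$. Also, $\|\eps(T)-z_+(T)\|_{\dH}\les\beta(T)$.

Suppose that \eqref{small} holds and $|H|,|P|\le1$ on $[t,T]$, where $t\ge T_0-1$. Then $d(s)\ge c_1s$ there. The backward form of Proposition~\ref{prop:main} applies with $\delta_I\les\beta(t)$, and gives
\begin{equation}\label{back}
\begin{aligned}
\|\eps\|_{S([t,T])}&+\|\eps(t)-z_+(t)\|_{\dH}+\rho(t)\\
&+\sum_j\big(|\lambda_j(t)-\lambda_j^0|+|v_j(t)-v_j^0|\big)\les\beta(t).
\end{aligned}
\end{equation}
This improves \eqref{small} and prevents blow-up. By Lemma~\ref{lem:v} and \eqref{mbd},
$$\dot H_j=-\big(\kappa\lambda_j^{-2}+\dot\beta/\beta\big)H_j+O(\beta),\qquad t\dot P=-P+O(\beta).$$
So as time decreases, $|H|$ and $|P|$ can reach $1$ only transversally.

Suppose that for every $(h,\zeta)$ we have $\max(|H|,|P|)\ge1$ somewhere in $[T_0,T]$. The value of $(H,P)$ at the largest such time is then a continuous nonvanishing function of $(h/\beta(T),\zeta)$. On the boundary of the product of balls it is close to the identity. This is impossible, as in the previous proof. We thus obtain a solution $u_T$ satisfying $|P|<1$ and \eqref{back} on $[T_0,T]$.

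Now let $T\to\infty$. After the phases at $T_0$ are reduced modulo $2\pi$, the modulation parameters are bounded at $T_0$ and uniformly Lipschitz. On compact intervals, $u_T$ is bounded in $S\cap L^\infty\dH$ and $\partial_tu_T$ is bounded in $L^\infty\dot H^{-1}$. Along a sequence, the parameters therefore converge locally uniformly. Likewise $u_T$ converges in $C_{\rm loc}([T_0,\infty);L^2_{\rm loc})$, and weakly in $\dH$ at each time.

The limit $u$ solves \eqref{NLS} in distributions, and $\nabla f(u)\in L^2_{\rm loc}L^{q'}$. By the Strichartz estimates, $u$ is continuous in $\dH$. The bounds \eqref{back} pass to the limit. So do the bounds $\dot y_j=2v_j^0+O(\beta)$ and $\dot\theta_j=|v_j^0|^2+O(\beta)$, which hold almost everywhere. Hence $u$ has the required final state.

If $u_+=0$, then $\beta(t)\les t^{-2}$ is integrable. In this case we omit $\zeta$ and $P$, and take $\sigma_j^T$ to be the parameters of the prescribed soliton at time $T$. By \eqref{mbd} and \eqref{back}, $\sigma_j(t)$ stays within $O(t^{-1})$ of the prescribed parameters. This maintains $d(t)\ge c_1t$, and the same argument gives the last assertion.
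\end{proof}

\section{A spectral lemma and an integral estimate}\label{sec:spec}

The absence of nonzero embedded eigenvalues for the linearization at $W$ was recently proved by Kim \cite{Kim1}. To keep the paper self-contained we give a short proof by a sign argument started at infinity. For the one-dimensional problem, see \cite{CGP} and its references.

\begin{lemma}\label{lem:embedded}
Let $\tau\in\R\setminus\{0\}$. If $a,g\in L^2$ satisfy $L_+a=-\tau g$ and $L_-g=-\tau a$, then $a=g=0$.
\end{lemma}

\begin{proof}
We may assume that $\tau>0$ and that $a,g$ are real. They are smooth. Project onto a spherical harmonic of degree $\ell$, and suppose that the radial profiles $a(r),g(r)$ are not both zero. The functions $r^{\frac{n-1}2}(a\pm g)$ solve the decoupled equations $G_\pm''=\pm\tau G_\pm$, up to a coupling with coefficients $O(r^{-2})$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, there is a basis of solutions asymptotic to those of the decoupled system. Only the decaying one is square integrable. So, after a change of sign, $a$ and $g$ are positive for large $r$, and they decay exponentially along with their derivatives.

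Let $\ell\ge1$. The function $\zeta=-W'$ is positive, and $L_\pm\zeta\ge0$ in this sector. Let $(r_1,\infty)$ be the largest interval on which $a,g>0$. For $r>r_1$,
$$r^{n-1}(\zeta a'-a\zeta')(r)=-\int_r^\infty(\tau g\zeta+aL_+\zeta)s^{n-1}\,ds<0,$$
and the same holds with $a$ and $g$ exchanged and $L_-$ in place of $L_+$. Thus $a/\zeta$ and $g/\zeta$ are decreasing on $(r_1,\infty)$, which forces $r_1=0$. As $r\to0$ the left side tends to zero and the right side does not, a contradiction.

Let $\ell=0$. Put
\begin{gather*}
A=a/W,\qquad G=g/W,\qquad \mu=r^{n-1}W^2,\\
\mathcal D=\mu^{-1}\partial_r\mu\,\partial_r,\qquad \mathcal N=\mathcal D+(p-1)U .
\end{gather*}
The equations become $\mathcal DG=\tau A$ and $\mathcal NA=\tau G$. The increasing function $\omega=\frac{r^2-1}{r^2+1}$ satisfies $\mathcal N\omega=0$, because $L_+\Lambda W=0$.

The function $\Phi(r)=\int_r^\infty A\mu=-\mu G'/\tau$ is positive for large $r$ and vanishes at $r=0$. Let $r_1$ be its largest zero. Then $G$ is decreasing and positive on $[r_1,\infty)$, and
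$$(A\mu)(r_1)=-\Phi'(r_1)\le0,\qquad \int_{r_1}^\infty AU\mu=\int_{r_1}^\infty\Phi U'<0 .$$
For $\zeta$ equal to $\omega$ plus a constant, Green's formula reads
\begin{equation}\label{green}
\int_r^\infty(\tau G\zeta-A\,\mathcal N\zeta)\mu=\mu(A\zeta'-A'\zeta)(r).
\end{equation}
If $r_1>1$, take $\zeta=\omega$. Then $A/\omega$ decreases to zero on $[r_1,\infty)$, so $A(r_1)>0$, a contradiction. If $r_1\le1$, take $r=r_1$ and $\zeta=\omega-\omega(r_1)$. Now $\mathcal N\zeta=(p-1)|\omega(r_1)|U$, so the left side of \eqref{green} is positive. The right side is $(A\mu\omega')(r_1)\le0$, again a contradiction.
\end{proof}

It remains to construct the test function used in Section~\ref{sec:disp}.

\begin{proof}[Proof of Lemma~\ref{lem:Psi}]
Extend $v$ by constants to $\R$, and write $r=\la x\ra$. Fix $\varphi\in C_c^\infty(-1,1)$ with integral one, and a smooth cut-off $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
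\begin{gather*}
\tilde v(t,r)=\int v(t-r^2s)\varphi(s)\,ds,\qquad k(t,r)=r\int\Big\la\frac{t-s}{r^2}\Big\ra^{-4}|\dot v(s)|\,ds,\\
\Theta=x\cdot\big(\tilde v(t,r)-v(t)\big),\qquad \Psi=e^{-i\Theta}\chi_0(k).
\end{gather*}
Since $k/r\to\|\dot v\|_{L^1}$ as $r\to\infty$, the statement about the support holds. Write $\tilde v-v$ and the derivatives of $\tilde v$ as integrals of $\dot v$ over $|t-s|\le r^2$. This gives
$$|\nabla^l\Theta|+|\nabla^lk|\les r^{-l}k\quad(l=0,1,2),\qquad |x\cdot\partial_t\tilde v|+|\partial_tk|\les r^{-2}k .$$
In $(\partial_t-i\dot v\cdot x)\Psi$ the two terms containing $\dot v(t)$ cancel. With $k_\flat=k\mathbf 1_{\{k\le2\}}$, we obtain $|\Psi|+r|\nabla\Psi|\les1$ and
$$e_\Psi^2\les r^{2-2n}k+r^{4-2n}k_\flat^2 .$$

Since $\int k\,dt\les r^3\|\dot v\|_{L^1}$ and $r^{5-2n}\in L^1(\R^n)$, the first term has the required integral. For the second, let $H(k)=\min(k,1/k)^{1/2}$, so that $k_\flat\les H(k)$. Peetre's inequality shows that $k(t,r)$ and $k(s,r)$ agree up to a factor of at most $4\la(t-s)/r^2\ra^4$. Hence
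\begin{align*}
\int k_\flat^2\,dt\le\int k\,k_\flat\,dt&\les r\int|\dot v(s)|\,H(k(s,r))\int\Big\la\frac{t-s}{r^2}\Big\ra^{-2}dt\,ds\\
&\les r^3\int|\dot v(s)|\,H(k(s,r))\,ds .
\end{align*}
Since $n\ge7$, it follows that
$$\iint r^{4-2n}k_\flat^2\,dx\,dt\les\int|\dot v(s)|\int_1^\infty H(k(s,r))\,\frac{dr}r\,ds .$$
Finally, $k(s,r)/r$ is nondecreasing in $r$. Let $r_*$ be the least $r\ge1$ with $k(s,r)\ge1$. Then $H(k(s,r))\le\min(r/r_*,r_*/r)^{1/2}$, so the inner integral is at most $4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agm} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa 2 (1975).

\bibitem{Bec} M. Beceanu, \emph{A critical center-stable manifold for Schr\"odinger's equation in three dimensions}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

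\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).

\bibitem{CJ} G. Chen and J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein--Gordon equations}, Comm. Math. Phys. 405 (2024).

\bibitem{CM} G. Chen and A. Moutinho, \emph{Asymptotic stability of multi-solitons for 1d supercritical NLS}, preprint (2025).

\bibitem{CL} E. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.

\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).

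\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988).

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{GGodd} M. Goldberg and W. R. Green, \emph{Dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues I: The odd dimensional case}, arXiv:1409.6323.

\bibitem{GGeven} M. Goldberg and W. R. Green, \emph{Dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues II: The even dimensional case}, arXiv:1409.6328.

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

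\bibitem{Jend} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017); arXiv:1610.01093.

\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension 6}, arXiv:2608.16186.

\bibitem{Jen} A. Jensen, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions. Results in $L^2(\R^m)$, $m\ge5$}, Duke Math. J. 47 (1980).

\bibitem{JN} A. Jensen and G. Nenciu, \emph{A unified approach to resolvent expansions at thresholds}, Rev. Math. Phys. 13 (2001).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

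\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).

\bibitem{Kim1} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{Kim2} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.

\bibitem{MM} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

\bibitem{MM2} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations}, Duke Math. J. 133 (2006).

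\bibitem{Mer} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, arXiv:1510.04479.

\bibitem{OP} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$}, St. Petersburg Math. J. 25 (2014).

\bibitem{Per} G. Perelman, \emph{Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations 29 (2004).

\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, \emph{Asymptotic stability of $N$-soliton states of NLS}, arXiv:math/0309114.

\bibitem{Sch} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation}, arXiv:2308.01883.

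\bibitem{TV} T. Tao and M. Visan, \emph{Stability of energy-critical nonlinear Schr\"odinger equations in high dimensions}, Electron. J. Differential Equations 2005, No. 118.

\end{thebibliography}

\end{document}
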